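\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}
\usepackage[colorlinks]{hyperref}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\KU}{\mathbf{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\Fun}{\mathrm{Fun}}
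\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RU}{\mathrm{RU}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\thick}{\mathrm{thick}}

\title{Permutation modules over regular ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative ring spectrum whose homotopy groups form a regular noetherian ring. We show that every perfect $R$-module with an action of a finite group is built from permutation modules by cones and retracts. This answers a question of Mathew for complex $K$-theory and for all Lubin--Tate theories. It also settles Treumann's conjecture on genuine equivariant $p$-adic $K$-theory, which is true after a necessary correction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

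Let $R$ be a commutative ring spectrum and $G$ a finite group. Write $\Rep(G,R)=\Fun(BG,\Perf(R))$ for the $\infty$-category of perfect $R$-modules with a $G$-action. Each finite $G$-set $X$ gives an object $R[X]$, a permutation module. In Question 2 of the appendix to \cite{Tre}, Mathew asks whether these generate $\Rep(G,R)$ as a thick subcategory. The main theorem of that appendix says that they do when $R$ is $p$-adic $K$-theory $\KU_p$ and $G=\bZ/p$. We prove the following.

\begin{theoremA}
Let $R$ be a commutative ring spectrum such that $\pi_*R$ is a regular noetherian commutative ring. For every finite group $G$, the category $\Rep(G,R)$ is generated as a thick subcategory by the modules $R[G/H]$, where $H$ is commutative of prime power order. The same holds for a compact Lie group $G$, with $H$ running through the closed commutative subgroups.
\end{theoremA}

The hypothesis holds for periodic and connective complex $K$-theory, for $\KU_p$ and its unramified extensions $\KU_q$, and for Lubin--Tate theories of every height. The conclusion also holds for $KO$ and $ko$ (\S\ref{subsec:descent}).

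\subsection{Mathew's question}
For a discrete regular ring, generation by permutation modules is due to Rouquier, Mathew \cite[Th.~A.4]{Tre}, and Balmer--Gallauer \cite{BG1,BG2}. Without regularity it can fail \cite[Ex.~A.3]{Tre}. Mathew's argument for discrete rings filters a module by its homotopy groups, which is impossible over a periodic ring. His argument for $\KU_p$ \cite[Th.~A.11]{Tre} relies on the classification of $\bZ_p[\bZ/p]$-lattices. That argument needs no retracts, but we will see in \S\ref{subsec:retracts} that retracts cannot be avoided for $\bZ/p\times\bZ/p$ when $p$ is odd.

For a Lubin--Tate theory $E$, the question is recorded as open by Barthel, Castellana, Heard, Naumann and Pol \cite[\S7]{BCHNP}. I know of no earlier answer in height at least two, even for $\bZ/p$. Those authors classify the thick tensor ideals of compact modules over Borel-equivariant $E$-theory, a category which is the thick subcategory of $\Rep(G,E)$ generated by permutation modules. Theorem A therefore extends their classification to all representations:

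\begin{corollary*}
For a Lubin--Tate theory $E$ and a finite group $G$, the thick tensor ideals of $\Rep(G,E)$ are in bijection with the specialization-closed subsets of $\mathrm{Spec}\,E^0(BG)$.
\end{corollary*}

\subsection{Genuine equivariant $K$-theory}
\label{intro:genuine}
Let $\KU_{G,q}$ be genuine $G$-equivariant $K$-theory, completed at $p$ and extended to $\bZ_q$. Treumann conjectures in \cite[\S1.6]{Tre} that its category of compact modules is $\bigoplus_c\Rep(Z_G(c),\KU_q)$. Here $c$ runs through representatives of the conjugacy classes of order prime to $p$, and $Z_G(c)$ is the centralizer. In \S\ref{sec:K} we prove

\begin{theoremB}
Suppose $\bZ_q$ contains a primitive $m$th root of unity, where $m$ is the prime-to-$p$ part of the exponent of $G$. Then there is a symmetric monoidal equivalence
\[
\LMod(\KU_{G,q})^\omega\;\simeq\;\bigoplus_c\Rep\big(Z_G(c)/\langle c\rangle,\KU_q\big).
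\]
\end{theoremB}

For $p$-groups this is exactly the conjecture. In general the quotient by $\langle c\rangle$ cannot be omitted. If $G$ has prime order $\ell\neq p$, Theorem B gives $2\ell-1$ copies of the indecomposable category $\Perf(\KU_q)$, while the conjecture as printed gives $\ell^2$.

\subsection{Support}
\label{intro:support}
For $q$ large, the minimal primes of the character ring $Z(\KU_q[G])$ are described in \cite[\S1.9]{Tre} by pairs $(u,L)$. Here $u\in G$ has $p$-power order and $L$ is an irreducible complex representation of $Z_G(u)$. It is predicted in \cite[\S1.10]{Tre} that some of these primes support no finite type module. We confirm this in \S\ref{subsec:support}.

\begin{corollary*}
The prime attached to $(u,L)$ lies in the support of some object of $\Rep(G,\KU_q)$ if and only if $u$ acts trivially on $L$.
\end{corollary*}

\subsection{The method}
Representations of a torus over a regular ring spectrum are generated by the unit. In \S\ref{sec:regular} we use this to reduce Theorem A to $G=\bZ/p$, at the cost of enlarging $R$. For that group, one must show that a generator $g$ acts unipotently once the Euler class is inverted.

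Suppose it does not. Then $g$ has a primitive $p$th root of unity $\zeta$ as an eigenvalue, at a point with values in a discrete valuation ring. Taking tensor powers, every $\zeta^j$ occurs at the same point. In \S\ref{sec:cyclic} we extract a module of rank one for each $j$, and show that these $p$ modules filter the free module. This is a contradiction, because the free module vanishes when the Euler class is inverted.

\subsection{Questions}
Theorem A says nothing about the sphere or about $MU$, whose homotopy rings are not noetherian. Do permutation modules generate there? The proof also uses tensor powers in an essential way, and I do not know what happens for associative ring spectra with regular homotopy.

\subsection{Notation}
``Commutative'' means $\mathrm{E}_\infty$ and ``associative'' means $\mathrm{E}_1$. In a stable $\infty$-category, $\Hom(M,N)$ is the mapping spectrum, $[M,N]$ is its $\pi_0$, and $M/a$ is the cone on a self-map $a$. We write $\thick(\cdots)$ for the thick subcategory generated by a list of objects. A spectrum is \emph{even} if its odd homotopy groups vanish. The stalk of a local system $N$ at the basepoint is $N_e$.

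If a spectrum is $a$-complete, its homotopy groups are derived $a$-complete, and a derived $a$-complete module $Q$ with $Q=aQ$ is zero. We include this fact under the name of Nakayama's lemma.

\section{Representations over a regular ring spectrum}
\label{sec:regular}

Let us call a commutative ring spectrum $R$ \emph{regular} if $\pi_*R$ is commutative in the ungraded sense and noetherian, and every finitely generated graded module has finite projective dimension. By induction on projective dimension, an $R$-module is then perfect if and only if its homotopy is finitely generated.

The ring $\pi_*R$ is a finite product of graded domains, and $R$ splits accordingly. A factor that is not even has $2=0$, so it receives a ring map from $H\bF_2$ by Mahowald's theorem. In all cases $R$ is complex orientable. Fix an orientation $x\in\pi_{-2}R^{hS^1}$.

\subsection{Tori}
\label{subsec:tori}
The following is a variant of the unipotence results of \cite{MNN1}.

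\begin{lemma*}
Let $R$ be regular and let $T$ be a torus. Then $R^{hT}$ is regular, and $(-)^{hT}$ is a symmetric monoidal equivalence $\Rep(T,R)\simeq\Perf(R^{hT})$.
\end{lemma*}

\begin{proof}
By induction we may take $T=S^1$. Put $B=R^{hS^1}$. The graded power series ring $\pi_*B=\pi_*R[[x]]$ is noetherian. It is regular because $x$ is a nonzerodivisor, lies in every maximal homogeneous ideal, and has regular quotient.

The Gysin sequence identifies the cone on $x:\Sigma^{-2}R\to R$ in $\Rep(S^1,R)$ with the coinduced module $\Sigma^{-1}R[S^1]$. Hence $N^{hS^1}/x\simeq N_e$ for every local system $N$ of $R$-modules on $BS^1$. The spectrum $N^{hS^1}$ is $x$-complete, as one sees by filtering $BS^1$ by skeleta. If $N_e$ is perfect, Nakayama's lemma shows that $\pi_*N^{hS^1}$ is finitely generated, so $N^{hS^1}$ is perfect over $B$.

The symmetric monoidal functor $-\otimes_BR:\Perf(B)\to\Rep(S^1,R)$ is fully faithful, since it is so on the unit. The counit $N^{hS^1}\otimes_BR\to N$ is the equivalence $N^{hS^1}/x\simeq N_e$ on stalks, so this functor is essentially surjective.
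\end{proof}

It follows that for a finite group $\Gamma$ there is an equivalence
\begin{equation}
\label{eq:torus}
\Rep(T\times\Gamma,R)\simeq\Rep(\Gamma,R^{hT})
\end{equation}
which matches the permutation modules of $\Gamma$ on the two sides.

\subsection{Coning off group elements}
\label{subsec:cone}
If $G$ is commutative, each $h\in G$ acts as a monoidal automorphism of the identity functor of $\Rep(G,R)$.

\begin{lemma*}
Let $G$ be a finite commutative group, let $h_1,\dots,h_s$ generate a subgroup $G_0$, and let $M\in\Rep(G,R)$. There are a torus $T$ and a homomorphism $G\to T\times G/G_0$, lifting the projection, such that the iterated cone $M/(h_1-1,\dots,h_s-1)$ is restricted from $\Rep(T\times G/G_0,R)$.
\end{lemma*}

\begin{proof}
For a commutative compact Lie group $\Gamma$ and $h\in\Gamma$, put $\Gamma'=(\Gamma\times\mathbf{R})/\langle(h,-1)\rangle$. This is a compact group containing $\Gamma$, with $\pi_0\Gamma'=\pi_0\Gamma/\langle h\rangle$. As a space with left and right $\Gamma$-actions it is the mapping torus of translation by $h$. Therefore $\Res^{\Gamma'}_\Gamma\Ind_\Gamma^{\Gamma'}M\simeq M/(h-1)$.

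Apply this to $h_1,\dots,h_s$ in turn. The result is a commutative compact Lie group with component group $G/G_0$, and any such group is the product of $G/G_0$ with a torus.
\end{proof}

Taking $G_0=G$ and using \S\ref{subsec:tori}, we find for regular $R$ that
\begin{equation}
\label{eq:allcones}
M/(h_1-1,\dots,h_s-1)\in\thick(R)\qquad\text{if the $h_i$ generate $G$.}
\end{equation}

\subsection{Reduction to groups of prime order}
\label{subsec:reduction}

\begin{prop*}
Suppose Theorem A holds for all groups of prime order and all regular $R$. Then it holds in general.
\end{prop*}

\begin{proof}
We begin with a standard use of flag varieties, as in \cite{MNN2}. Embed $G$ in a unitary group and let $F$ be the variety of complete flags. By the projective bundle theorem, $R$ is a retract of $R[F]$ in $\Rep(G,R)$. The manifold $F$ is a finite $G$-CW complex \cite{Ill} with commutative isotropy groups. So each $M$ lies in the thick subcategory generated by the objects $M\otimes R[G/H]=\Ind_H^G\Res_H^GM$ with $H$ commutative. Induction carries $R[H/H']$ to $R[G/H']$, so we may assume $G$ is commutative. By \eqref{eq:torus} we may also assume it is finite.

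If $G_p$ is a Sylow subgroup, the composite $R\to R[G/G_p]\to R$ of transfer and projection is multiplication by $[G:G_p]$ on stalks. These indices have no common factor, so $R$ is a retract of $\bigoplus_pR[G/G_p]$. We are thus reduced to a commutative $p$-group $G$, and we induct on its order.

Let $\cI\subset\Rep(G,R)$ be the thick tensor ideal generated by the $R[G/H]$ with $H\neq G$. By induction it is generated by these objects as a thick subcategory. It remains to show that the Verdier quotient $\cQ=\Rep(G,R)/\cI$ is generated by $R$.

Put $\Lambda=\bZ[1/p,\mu_{|G|}]$. Tensor the hom groups of the homotopy category of $\cQ$ with $\Lambda$, and split idempotents. In the resulting rigid additive tensor category, each object splits as $M=\bigoplus_\chi M_\chi$, where $G$ acts on $M_\chi$ by the character $\chi$. We claim that $M_\chi=0$ for $\chi\neq1$.

Suppose not. A dualizable object $U$ is a retract of $U\otimes U^\vee\otimes U$, so the tensor powers of $M_\chi$ are nonzero. Replacing $M$ by a tensor power, we may assume $\chi$ has order $p$. Let $h_1,\dots,h_s$ generate $G_0=\ker\chi$. The functor $\theta(N)=[M_\chi,N]$ is homological on $\cQ$, and $\theta(M)\neq0$. Each $h_i-1$ acts on $\theta$ by zero, so $\theta$ is nonzero on $M'=M/(h_1-1,\dots,h_s-1)$.

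On the other hand, apply \S\ref{subsec:cone}, \eqref{eq:torus}, and our hypothesis for the group $G/G_0$ and the regular ring $R^{hT}$. They show that $M'\in\thick(R,R[G/G_0])$. The second generator is zero in $\cQ$, and $\theta$ vanishes on the shifts of $R$ because $\chi\neq1$. So $\theta(M')=0$, a contradiction. This proves the claim.

Thus for each $h\in G$ and $M\in\cQ$, some $p^a(h-1)$ acts on $M$ by zero. Since $(h-1)^{|G|}\in p\bZ[G]$, the element $h-1$ acts nilpotently, and so $M\in\thick(M/(h-1))$ in $\cQ$. Applying this successively to generators of $G$, we conclude from \eqref{eq:allcones} that $M\in\thick(R)$ in $\cQ$.
\end{proof}

\subsection{Descent}
\label{subsec:descent}
Let $R\to R'$ be a map of commutative ring spectra with $R'$ regular. Suppose that $R$ and $R'$ generate the same thick subcategory of $\Mod(R)$. Then the conclusion of Theorem A for $R'$ implies it for $R$. Indeed $M\in\thick(M\otimes_RR')$, and $R'[G/H]\in\thick(R[G/H])$. This applies to $KO$ and $ko$, whose complex versions are cones on the nilpotent element $\eta$.

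\section{The cyclic group of order $p$}
\label{sec:cyclic}

Let $C\subset S^1$ be the subgroup of order $p$, with generator $g=e^{2\pi i/p}$. Let $R$ be regular and $B=R^{hS^1}$. The category $\Rep(C,R)$ is $B$-linear.

The spectrum $\End(M)$ is the homotopy fixed points of $S^1$ on the representation coinduced from $M\otimes M^\vee$. So by \S\ref{subsec:tori} it is a perfect $B$-module, and for any map $R\to R'$ of regular ring spectra, with $B'=R'^{hS^1}$,
\begin{equation}
\label{eq:basechange}
\End(M\otimes_RR')\simeq\End(M)\otimes_BB'.
\end{equation}

\subsection{A nilpotence statement}
\label{subsec:nilp}

\begin{prop*}
For every $M\in\Rep(C,R)$, the element $x(g-1)\in\pi_*\End(M)$ is nilpotent.
\end{prop*}

This implies Theorem A. Indeed, it shows that $M\in\thick(M/x,M/(g-1))$. The object $M/x\simeq\Sigma^{-1}M\otimes R[S^1]$ lies in $\thick(R[C])$, because $C$ acts freely on the circle. The object $M/(g-1)$ lies in $\thick(R)$ by \eqref{eq:allcones}. Now apply \S\ref{subsec:reduction}.

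The rest of the section proves the Proposition. The $p$-series $[p](x)=px+\cdots$ vanishes in $R^*(BC)$, so $x$ acts by zero if $p$ is invertible. If $p=2=0$ in $R$, then $(g-1)^2=0$. These remarks dispose of the factors of $R$ that are not even. So let $R$ be even, and \emph{suppose for a contradiction that $x(g-1)$ is not nilpotent on $M$}.

\subsection{A discrete valuation ring}
\label{subsec:dvr}
We change the coefficients three times. Localizations and completions of commutative ring spectra are taken as in \cite[Ch.~7]{SAG}.

First, replace $R$ by the regular ring spectrum $R((z))=R^{hS^1}[z^{-1}]$, where $z$ is another name for the orientation. The cone on $z:\Sigma^{-2}R^{hS^1}\to R((z))$ is a free $R$-module on $1,z^{-1},z^{-2},\dots$. So $R\to R((z))$ splits as a map of $R$-modules, and $x(g-1)$ remains non-nilpotent. From now on $R$ is $2$-periodic, and we rescale $x$ to have degree zero. Put $\cO=\pi_0R$ and $\cE=[M,M]$, a finite module over $\cO[[x]]$.

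Second, choose a maximal ideal $(\fm,x)$ of $\cO[[x]]$ at which $x(g-1)$ is not nilpotent, and replace $R$ by its completed localization at $\fm$. By \eqref{eq:basechange} and faithful flatness, $x(g-1)$ remains non-nilpotent. Now $\cO$ is a complete regular local ring, and $p\in\fm$ by the remark on the $p$-series.

Among the primes of the complete local ring $\cO[[x]][C]$ which lie in the support of $\cE$ and do not contain $x(g-1)$, choose a maximal one. The quotient by this prime is a complete local domain, not a field, which becomes a field when $x(g-1)$ is inverted. It therefore has dimension one. Its normalization $V$ is finite over it and is a complete discrete valuation ring. Write $x_0$ and $\zeta$ for the images of $x$ and $g$ in $V$. Then $x_0$ has finite valuation $n\geq1$, the element $\zeta$ is a primitive $p$th root of unity, and
\begin{equation}
\label{eq:point}
\cE\otimes_{\cO[[x]][C]}\Frac(V)\neq0.
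\end{equation}
The residue field $\bF$ of $V$ has characteristic $p$. As $p\neq0$ in $V$, the module $V/\fm V$ has finite length over $\cO$, so $V$ is finite over $\cO$.

Third, form the monoid algebra $R[w^{\pm1},y,w_1,\dots,w_r]$. Map its $\pi_0$ onto $V$ by sending $w$ to $\zeta$, $y$ to a uniformizer, and the $w_i$ to generators of $V$ over $\cO$. Let $R'$ be the completed localization at the preimage of the maximal ideal of $V$. Then $\cO'=\pi_0R'$ is a complete regular local ring surjecting onto $V$, so the kernel is generated by a regular sequence $f_1,\dots,f_d$.

Put $B'=R'^{hS^1}$ and $M'=M\otimes_RR'$. Choose a lift $\xi\in y^n\cO'$ of $x_0$, and let
\[
\fq=(f_1,\dots,f_d,x-\xi)\subset\pi_0B'=\cO'[[x]].
\]
This is the kernel of the map to $V$ that sends $x$ to $x_0$.

\subsection{Tensor powers}
\label{subsec:powers}
Let us call an object of $\Rep(C,R')$ \emph{visible} if no element of $\cO'[[x]]\setminus\fq$ acts on it by zero. The invisible objects form a thick tensor ideal. Put
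\[
Y=M'/(g-w),\qquad Y_j=Y^{\otimes j}/(g-w^j)\qquad(j=1,\dots,p).
\]

\begin{lemma*}
Each $Y_j$ is visible.
\end{lemma*}

\begin{proof}
The map $\cO[[x]]\to\cO'[[x]]$ is flat. So \eqref{eq:basechange} and \eqref{eq:point} show that $[M',M']\otimes_{\cO'[[x]][C]}\Frac(V)$ is nonzero. The element $g-w$ acts on it by zero, and hence is not invertible in $[M',M']_\fq$. Thus $Y$ is visible. So is $Y^{\otimes j}$, because $Y$ is a retract of $Y^{\otimes j}\otimes(Y^\vee)^{\otimes(j-1)}$.

The square of $g-w$ is zero on $Y$. On $Y^{\otimes j}$, the action of $g$ is therefore a product of $j$ commuting operators, each of which differs from $w$ by a nilpotent. So $g-w^j$ is nilpotent there, and $Y^{\otimes j}\in\thick(Y_j)$.
\end{proof}

\subsection{The algebra $A$}
\label{subsec:A}
We need to realize $V$ by an associative ring spectrum. Quotients of even rings are associative by \cite{Ang,HW}. We use their construction as Thom spectra \cite{BSS}, which gives a little more control.

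\begin{lemma*}
Let $B_1\to B_2$ be a map of even commutative ring spectra that is surjective on homotopy groups, with $\pi_0B_1$ local and $B_2$ possibly zero. Let $f\in\pi_0B_1$ be a nonunit in the kernel. Then $B_1/f$ has the structure of an associative $B_1$-algebra with a $B_1$-algebra map to $B_2$.
\end{lemma*}

\begin{proof}
The fiber of $B^2\GL_1(B_1)\to B^2\GL_1(B_2)$ has no odd homotopy groups, and $1+f$ is an element of its $\pi_2$. The corresponding map from $S^2$ extends over $\bC P^\infty$. Looping gives a loop map $S^1\to B\GL_1(B_1)$, whose Thom spectrum is an associative $B_1$-algebra with underlying module $B_1/f$. The loop map becomes null over $B_2$. So the base change of this algebra to $B_2$ is $B_2[S^1]$, which maps to $B_2$.
\end{proof}

The variable $y$ comes from a commutative monoid, so the quotients $R'/y^a$ are commutative $R'$-algebras, obtained by base change from the pointed monoid algebras $\bS[y]/y^a$. By the Lemma, $A_0=\bigotimes_iR'/f_i$ is an associative $R'$-algebra, and $B'/(x-\xi)$ is an associative $B'$-algebra with a map to $R'/y^n$. Put
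\[
\cA=A_0\otimes_{R'}B'/(x-\xi),\qquad k=A_0\otimes_{R'}R'/y.
\]
These are even and $2$-periodic, with $\pi_0\cA=V$ and $\pi_0k=\bF$. In particular a $k$-module is determined by two $\bF$-vector spaces, its $\pi_0$ and $\pi_1$.

Let $A$ be the algebra in $\Rep(S^1,R')$ that corresponds to $\cA$ under \S\ref{subsec:tori}. It has three properties that we will use.

\subsubsection{The stalk}
\label{sss:stalk}
The algebra map $A_e=\cA\otimes_{B'}R'\to A_0\otimes_{R'}R'/y^n$ is an equivalence, since both sides are even and it induces $V/x_0=V/y^n$ on $\pi_0$. Hence $A_e$ maps to $k$, and $A_e$ has a finite filtration by bimodules with subquotients $k$.

\subsubsection{The quotient by $y$}
\label{sss:quot}
Let $e_*$ denote coinduction from the basepoint of $BS^1$. The map $A_e\to k$ induces an algebra map $A/y\to e_*k$. On homotopy fixed points this is the equivalence $\cA/y\to k$. Homotopy fixed points for $S^1$ are conservative, by the proof in \S\ref{subsec:tori}, so $A/y\simeq e_*k$.

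\subsubsection{The annihilator}
\label{sss:ann}
The $f_i$ act by zero on the left $A$-module $A$, because its endomorphism ring is $V$.

\subsection{Twisted modules}
\label{subsec:twisted}
The algebra $A$ determines a local system $\cL_0$ of $R'$-linear stable $\infty$-categories on $BS^1$, with stalk $\LMod(A_e)$. Let $\cD$ be its category of sections over $BC$. This is the category of left $A$-modules in $\Fun(BC,\Mod(R'))$.

The variable $w$ gives an infinite loop map $\bZ\to\GL_1(R')$, and so a map $K(\bZ,2)\to B^2\GL_1(R')$. We may therefore twist $\cL_0$ by any class in $H^2(BS^1;\bZ)$. The map $BC\to BS^1$ is a principal circle bundle whose Chern class is $p$ times a generator. Let $\cL_j$ be the twist of $\cL_0$ by $j$ times this Chern class, and let $\cD_j$ be the category of sections of $\cL_j$ over $BS^1$.

The Chern class has a tautological trivialization on the total space, which identifies the sections of $\cL_j$ over $BC$ with $\cD$. We obtain $R'$-linear functors
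\[
\lambda_j:\cD\to\cD_j,\qquad\rho_j:\cD_j\to\cD,
\]
where $\rho_j$ is restriction and $\lambda_j$ is its left adjoint.

For any local system of categories on the base of a principal circle bundle, rotating the fibers gives a natural automorphism $\gamma$ of sections over the total space. It is the identity on sections restricted from the base. By base change, the restriction of the left pushforward of a section $U$ is $U/(\gamma-1)$.

For $\cL_0$ we denote this automorphism by $g$, since it is $1\otimes g$ on modules of the form $A\otimes U$. The tautological trivialization winds once along each fiber. So for $\cL_j$ the automorphism is $gw^{-j}$, provided we choose the sign of the twist suitably. Thus
\begin{equation}
\label{eq:twist}
g=w^j\text{ on }\rho_jN,\qquad\qquad\rho_j\lambda_jU\simeq U/(g-w^j).
\end{equation}

Let us say that an object of $\cD$ or $\cD_j$ is \emph{torsion} if some power of $y$ acts on it by zero. Torsion objects form a thick subcategory. Put $N_j=\lambda_j(A\otimes Y^{\otimes j})\in\cD_j$.

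\begin{lemma*}
The stalk of $N_j$ is a perfect $A_e$-module, the $f_i$ act on $N_j$ by zero, and $\rho_jN_j$ is not torsion.
\end{lemma*}

\begin{proof}
By \eqref{eq:twist}, $\rho_jN_j\simeq A\otimes Y_j$, which gives the first assertion. The second follows from \S\ref{sss:ann}.

For the third, note that $\End_\cD(A\otimes Y_j)=\cA\otimes_{B'}\End(Y_j)$. This is obtained from $\End(Y_j)$ by coning off generators of $\fq$. By \S\ref{subsec:powers}, the homotopy of $\End(Y_j)_\fq$ is nonzero, and it is finitely generated. By Nakayama's lemma, $\End_\cD(A\otimes Y_j)_\fq\neq0$. Since $y\notin\fq$, the assertion follows.
\end{proof}

\subsection{Reduction modulo $y$}
\label{subsec:mody}
Let $X$ be $BS^1$ or $BC$, and let $i$ be the map to $X$ from its homotopy fiber over the basepoint of $BS^1$. For $N$ in $\cD_j$ or $\cD$ respectively, put
\[
\overline{N}=k\otimes_{A_e}i^*N.
\]
For $N\in\cD_j$ this is a $k$-module. For $N\in\cD$ it is a local system of $k$-modules on a circle, with monodromy $g$.

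Let $\iota$ be the right adjoint of $N\mapsto\overline N$, given by restriction of scalars followed by $i_*$. The fibers of $i$ are circles, so $i_*$ satisfies the projection formula. Together with \S\ref{sss:quot}, this identifies $N\to N/y=(A/y)\otimes_AN$ with the unit of the adjunction. Hence
\begin{equation}
\label{eq:mody}
N/y\simeq\iota\overline{N},\qquad\qquad\Hom(N',N)/y\simeq\Hom(\overline{N'},\overline{N}).
\end{equation}

We draw two more consequences from \S\ref{sss:stalk}. First, every $\Hom(N',N)$ is $y$-complete, being a limit of $R'/y^n$-modules. Second, $N_e$ has a finite filtration whose subquotients are the stalk of $\overline N$. So $N=0$ if $\overline N=0$, and $N_e$ is even if the stalk of $\overline N$ is even.

\subsection{Modules of rank one}
\label{subsec:rankone}
The next proof is modeled on Langton's method of elementary modifications \cite{Lan}.

\begin{lemma*}
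Suppose $N\in\cD_j$ is not torsion and $\overline N$ is finite-dimensional. Then there is $L\in\cD_j$ with $\overline L\simeq k$, such that $N$ is a finite sum of shifts of $L$ and of the objects $L/y^a$.
\end{lemma*}

\begin{proof}
Put $\kappa=\iota(k)$, a torsion object. Its stalk is a limit over the circle $\Omega BS^1$. The twist changes the diagram by tensoring $k$ with a local system of monodromy $w^{\pm pj}$, and this is $1$ in $\pi_0k$. So the stalk is the same as in the untwisted case, where it is $A_e/y$ by \S\ref{sss:quot}. It follows that $\overline\kappa\simeq k\oplus\Sigma k$. The counit $\overline\kappa\to k$ is nonzero, so it is an isomorphism on $\pi_0$.

As $\kappa\neq0$, the functor $\iota$ is conservative. Both $\iota$ and $N\mapsto N/y$ preserve limits, so by \eqref{eq:mody} the functor $N\mapsto\overline N$ does too.

Define a tower $N=N^0\leftarrow N^1\leftarrow\cdots$ as follows. Choose a map $\overline{N^s}\to\Sigma k^{\oplus b}$ that is an isomorphism on $\pi_1$, and let $N^{s+1}$ be the fiber of the adjoint map $N^s\to\Sigma\kappa^{\oplus b}$. The map $\overline{N^s}\to\Sigma\overline\kappa^{\oplus b}$ is again an isomorphism on $\pi_1$. By the long exact sequence, $\overline{N^{s+1}}\to\overline{N^s}$ is injective on $\pi_0$ and zero on $\pi_1$. Each $\overline{N^s}$ is finite-dimensional, and it is nonzero because $N^s$ is not torsion.

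If $\pi_0\overline{N^s}=0$ for some $s$, put $N'=\Sigma N^s$. Otherwise the spaces $\pi_0\overline{N^s}$ stabilize at a nonzero value, and we put $N'=\varprojlim N^s$. In both cases $\overline{N'}$ is nonzero, even and finite-dimensional.

By \eqref{eq:mody} and completeness, $\End(N')$ is even, and $[N',N']$ is a $y$-adically complete ring without $y$-torsion whose quotient by $y$ is a matrix algebra over $\bF$. Lift an idempotent of rank one, and let $L$ be the corresponding summand of $N'$. Then $\overline L\simeq k$.

The image of $\cO'$ in $[L,L]$ is central and dense. So $[L,L]$ is commutative, and is a complete discrete valuation ring with uniformizer $y$. We have $\Hom(L,N)/y\simeq\overline N$, so by Nakayama's lemma the homotopy groups of $\Hom(L,N)$ are finitely generated over $[L,L]$. Write them as sums of cyclic modules. Their generators and relations give a map to $N$ from a finite sum of shifts of $L$ and the $L/y^a$, which becomes an equivalence after applying $\Hom(L,-)$. This functor is conservative, since modulo $y$ it is $N\mapsto\overline N$.
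\end{proof}

Apply this to $N_j$, and let $L_j\in\cD$ be the image under $\rho_j$ of the resulting object $L$. Since $\rho_jN_j$ is not torsion, $L_j$ is not torsion, and a shift of $L$ is a summand of $N_j$. With \eqref{eq:twist}, we have shown for $j=1,\dots,p$:
\begin{enumerate}
\item $L_j$ is not torsion;
\item $g-w^j$ and the $f_i$ act on $L_j$ by zero;
\item $\overline{L_j}$ is $k$, with trivial monodromy because $\zeta=1$ in $\bF$.
\end{enumerate}

\subsection{Filtering the free module}
\label{subsec:count}

\begin{lemma*}
For $1\leq i,j\leq p$ with $i\neq j$, the homotopy of $\Hom(L_i,L_j)$ is killed by a power of $y$, and $[L_i,L_j]=0$.
\end{lemma*}

\begin{proof}
By (2), the homotopy groups are $V$-modules killed by $\zeta^i-\zeta^j\neq0$. This proves the first assertion.

If $[L_i,L_j]$ were nonzero, then by \eqref{eq:mody} some map $L_i\to L_j$ would have nonzero reduction. By (3) and $\pi_1k=0$, a nonzero map $\overline{L_i}\to\overline{L_j}$ is an equivalence. So we would have $L_i\simeq L_j$, and the first assertion would contradict (1).
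\end{proof}

\begin{proof}[Proof of the Proposition of \S\ref{subsec:nilp}]
Let $P_0=A\otimes R'[C]\in\cD$, so that $\Hom(P_0,N)=N_e$. The stalk of $\overline{P_0}$ is even, and its $\pi_0$ is the regular representation $\bF[C]$. We construct fiber sequences
\[
P_i\to P_{i-1}\to L_i\qquad(i=1,\dots,p)
\]
with the following two properties.
\begin{enumerate}
\item[(a)] The stalk of $\overline{P_i}$ is even, and its $\pi_0$ is a submodule of $\bF[C]$ of dimension $p-i$.
\item[(b)] $\Hom(P_i,L_j)$ is even for $i<j\leq p$.
\end{enumerate}
For $i=0$, property (b) holds because $(L_j)_e$ is even, by (3) and \S\ref{subsec:mody}.

Suppose $P_{i-1}$ has been constructed. Since $g$ is unipotent on $\bF[C]$, the nonzero submodule in (a) has a nonzero invariant linear functional. This is induced by a map $\overline{P_{i-1}}\to\overline{L_i}$ of local systems on the circle. By (b) and \eqref{eq:mody}, that map lifts to a map $P_{i-1}\to L_i$. Let $P_i$ be its fiber. Then (a) is clear, and (b) follows from the Lemma and the exact sequence
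\[
\pi_1\Hom(P_{i-1},L_j)\to\pi_1\Hom(P_i,L_j)\to[L_i,L_j].
\]

At the last step $\overline{P_p}=0$, so $P_p=0$. Thus $P_0$ is an iterated extension of $L_1,\dots,L_p$, each occurring once. By the Lemma and (1),
\[
\Hom(P_0,L_1)[1/y]\simeq\Hom(L_1,L_1)[1/y]\neq0.
\]
But $\Hom(P_0,L_1)=(L_1)_e$ is killed by $y^n$. This contradiction proves the Proposition, and with it Theorem A.
\end{proof}

\section{Representations over $p$-adic $K$-theory}
\label{sec:K}

In this section $G$ is finite, and $\RU(G)$ is its complex representation ring. Equivariant $K$-theory is a global commutative ring spectrum \cite[\S6.4]{Sch}. What we need from this is that a surjection $H\to H'$ gives a map of commutative ring $H$-spectra from the inflation of $\KU_{H'}$ to $\KU_H$, transitively and compatibly with restriction. In particular $\KU_G$ is a $\KU$-algebra, and $\KU_{G,q}=\KU_G\otimes_\KU\KU_q$.

The compact $\KU_{G,q}$-modules are generated by the dualizable objects $\KU_{G,q}[G/H]$. The spectrum of maps from such an object to the unit is even, with $\pi_0$ equal to $\RU(H)\otimes\bZ_q$.

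\subsection{The comparison functors}
\label{subsec:psi}
Let $q$ and $m$ be as in Theorem B, and identify the $m$th roots of unity in $\bZ_q$ with those in $\bC$. The ring $\RU(G)\otimes\bZ_q$ is a product of local rings, indexed by the classes of elements $c$ of order prime to $p$; see \cite{Bon} and \cite[\S4.4]{Tre}. The idempotent $e_c$ is the characteristic function of the elements whose prime-to-$p$ part is conjugate to $c$. The residue map of the corresponding factor is evaluation at $c$, modulo $p$. These idempotents split the module category, and we treat one summand at a time.

Put $Z=Z_G(c)$ and $W=Z/\langle c\rangle$. Restrict to $Z$, take geometric fixed points for $\langle c\rangle$, and retain the underlying spectrum with its $W$-action. This symmetric monoidal functor carries $\KU_{G,q}$ to a commutative $\KU_q$-algebra with $W$-action. Its homotopy is obtained from that of $\KU_q$ by tensoring with $\RU(\langle c\rangle)$ and inverting the Euler classes of the nontrivial characters. So it is a product of copies of $\pi_*\KU_q$, indexed by the generators of $\langle c\rangle$.

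The group $W$ fixes the idempotents of this product. Project to the factor indexed by $c$. The unit map from $\KU_q$, with trivial action, to this factor is an equivalence. We obtain a symmetric monoidal functor
\[
\Psi_c:\LMod(\KU_{G,q})^\omega\to\Rep(W,\KU_q),\qquad\Psi_c(\KU_{G,q}[X])=\KU_q[X^c].
\]
It carries $e_c$ to $1$. On homotopy groups, this functor is a version of the translated restriction maps of \cite{Bon} and \cite[\S4.8]{Tre}. The quotient $W$ appears because $c$ acts trivially on $X^c$. For the same reason, $Z_G(g)$ should be replaced by $Z_G(g)/\langle g\rangle$ in \cite[Th.~4.3]{Tre}, a result we do not use.

\subsection{Proof of Theorem B}
We show that $\Psi_c$ is an equivalence on the summand cut out by $e_c$.

Let $S$ be a Sylow $p$-subgroup of $Z$ and put $H_0=\langle c\rangle\times S$. Inflate the characteristic function of $c$ from $\langle c\rangle$ to $H_0$, and induce it to $G$. The result has value $[Z:H_0]$ at $c$, so it is a unit in the local ring $e_c(\RU(G)\otimes\bZ_q)$. Thus $e_c\KU_{G,q}$ is a retract of $e_c\KU_{G,q}[G/H_0]$, and our summand is generated by the $e_c\KU_{G,q}[G/H]$ with $H\subset H_0$.

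By duality, $\Psi_c$ is fully faithful on the summand provided that, for such $H$, the map
\begin{equation}
\label{eq:compare}
e_c(\RU(H)\otimes\bZ_q)\to\KU_q^0\big(((G/H)^c)_{hW}\big)
\end{equation}
is bijective. The odd groups vanish on both sides. If $H$ does not contain $c$, it contains no conjugate of $c$, and both sides of \eqref{eq:compare} are zero.

Otherwise $H=\langle c\rangle\times S'$ with $S'\subset S$. Let $D$ be the set of $G$-conjugates of $c$ in $\langle c\rangle$. The left side is $\prod_{d\in D}\RU(S')\otimes\bZ_q$. The fibers of the surjection $(G/H)^c\to D$, $aH\mapsto a^{-1}ca$, are the $W$-orbits, and their stabilizers are isomorphic to $S'$. So the right side is $\prod_{d\in D}\KU_q^0(BS')$.

The $d$th component of \eqref{eq:compare} comes from a ring homomorphism on $\RU(\langle c\rangle)\otimes\RU(S')\otimes\bZ_q$. On $\RU(\langle c\rangle)$ it is evaluation at $d$, by construction. On $\RU(S')$ it is Atiyah's map, by compatibility with inflation. Since $S'$ is a $p$-group, Atiyah's map $\RU(S')\otimes\bZ_q\to\KU_q^0(BS')$ is an isomorphism \cite{Ati}. Hence so is \eqref{eq:compare}.

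The essential image of $\Psi_c$ is therefore a thick subcategory. If $\langle c\rangle\subset H\subset Z$, then $Z/H$ is a $W$-orbit in $(G/H)^c$. So the image contains every permutation module of $W$, and by Theorem A it is all of $\Rep(W,\KU_q)$. \qed

\subsection{Support}
\label{subsec:support}
Let us prove the Corollary of \S\ref{intro:support}. A minimal prime of $Z(\KU_q[G])$ lies outside the support of $M$ exactly when some element outside that prime acts on $M$ by zero. The objects with this property form a thick subcategory. By Theorem A, the prime therefore supports some object if and only if it supports some permutation module.

By the Example of \cite[\S1.10]{Tre}, the prime attached to $(u,L)$ supports $\KU_q[X]$ if and only if $L$ occurs in $\bC[X^u]$. This forces $u$ to act trivially on $L$. Conversely, if $u$ acts trivially on $L$, then $L$ occurs in $\bC[X^u]$ for $X=G/\langle u\rangle$. \qed

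\subsection{Retracts are necessary}
\label{subsec:retracts}

\begin{prop*}
Let $p$ be odd, let $C$ have order $p$, and let $G=C\times\Hom(C,\bC^*)$. The smallest stable subcategory of $\Rep(G,\KU_p)$ containing the permutation modules is a proper subcategory.
\end{prop*}

\begin{proof}
For $M\in\Rep(G,\KU_p)$, the groups $\pi_0$ and $\pi_1$ of $M^{hC}[1/x]$ are finite-dimensional vector spaces over $\KU_p^0(BC)[1/x]=\bQ_p(\zeta_p)$. Fix a nontrivial $\phi\in\Hom(C,\bC^*)$. The difference of its traces on these two spaces is additive in cofiber sequences. On $\KU_p[X]$ this difference is the number of $\phi$-fixed points in $X^C$, an integer.

Now consider the invertible module $M_E$ of \cite[\S3.6]{Tre}, attached to the evaluation pairing. Its restriction to $C$ is trivial, and $\phi$ acts on $\pi_0M_E^{hC}=\KU_p^0(BC)$ as multiplication by a nontrivial character of $C$. So on $M_E$ the difference of traces is a primitive $p$th root of unity, which is not an integer.
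\end{proof}

\begin{thebibliography}{BCHNP}

\bibitem[Ang]{Ang} V. Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. 12 (2008).

\bibitem[Ati]{Ati} M. F. Atiyah, \emph{Characters and cohomology of finite groups}, Publ. Math. IH\'ES 9 (1961).

\bibitem[BG1]{BG1} P. Balmer and M. Gallauer, \emph{Finite permutation resolutions}, Duke Math. J. 172 (2023), 201--229.

\bibitem[BG2]{BG2} P. Balmer and M. Gallauer, \emph{Permutation modules and cohomological singularity}, Comment. Math. Helv. 97 (2022), 413--430.

\bibitem[BCHNP]{BCHNP} T. Barthel, N. Castellana, D. Heard, N. Naumann and L. Pol, \emph{Quillen stratification in equivariant homotopy theory}, arXiv:2301.02212.

\bibitem[BSS]{BSS} S. Basu, S. Sagave and C. Schlichtkrull, \emph{Generalized Thom spectra and their topological Hochschild homology}, J. Inst. Math. Jussieu 19 (2020).

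\bibitem[Bon]{Bon} C. Bonnaf\'e, \emph{On the character ring of a finite group}, Publ. Math. Besan\c{c}on.

\bibitem[HW]{HW} J. Hahn and D. Wilson, \emph{Quotients of even rings}, arXiv:1809.04723.

\bibitem[Ill]{Ill} S. Illman, \emph{The equivariant triangulation theorem for actions of compact Lie groups}, Math. Ann. 262 (1983).

\bibitem[Lan]{Lan} S. G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[SAG]{SAG} J. Lurie, \emph{Spectral algebraic geometry}, book manuscript.

\bibitem[MNN1]{MNN1} A. Mathew, N. Naumann and J. Noel, \emph{Nilpotence and descent in equivariant stable homotopy theory}, Adv. Math. 305 (2017).

\bibitem[MNN2]{MNN2} A. Mathew, N. Naumann and J. Noel, \emph{Derived induction and restriction theory}, Geom. Topol. 23 (2019).

\bibitem[Sch]{Sch} S. Schwede, \emph{Global homotopy theory}, Cambridge University Press, 2018.

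\bibitem[Tre]{Tre} D. Treumann, \emph{Representations of finite groups on modules over $K$-theory}, with an appendix by A. Mathew, arXiv:1503.02477.

\end{thebibliography}

\end{document}
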